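\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{geometry}
\usepackage{parskip}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathbf}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\leg}[2]{\big(\tfrac{#1}{#2}\big)}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}

\title[Non-vanishing and mass of pullbacks]{Pullbacks of Saito-Kurokawa lifts and the conjectures of Liu and Young}
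\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Saito-Kurokawa lifts, pullbacks, Jacobi forms, non-vanishing of central $L$-values, modular forms modulo $2$, mass equidistribution}
\subjclass[2020]{Primary 11F46, 11F50, 11F67, Secondary 11F33, 11F37}

\begin{document}

\begin{abstract}
Let $F_f$ be the Saito-Kurokawa lift, of even weight $k$, of a Hecke eigenform $f$ of level one. Liu and Young conjectured that the pullback of $F_f$ to $\h\times\h$ is non-zero for $k\ge 16$, and that its normalised $L^2$-mass $N(F_f)$ tends to $2$.

We prove the first conjecture unconditionally for all sufficiently large $k$. Thus for every $f$ of large weight $2k-2$ there is an eigenform $g$ of weight $k$ with $L(1/2,\sym g\times f)\neq 0$. This was known for half of the forms $f$.

We prove the second conjecture, with a rate, under the Generalized Riemann Hypothesis. Unconditionally, we prove it for almost all $f$ of each large weight, and we show that $N(F_f)\ll k^{1/6+\epsilon}$ for every $f$. The previous exponent was $1-1/210$.
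\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the restriction of a Saito-Kurokawa lift (SK lift in short) to the diagonal $\h\times\h$ of the Siegel upper half-space of degree $2$. Throughout, $k$ is even and $B_k$ is the set of normalised Hecke eigenforms in the space $S_k$ of cusp forms on $\Gamma_1=\mathrm{SL}_2(\z)$. For $f\in B_{2k-2}$, let $F_f$ be its SK lift, of weight $k$, and let $F_f^\circ(\tau,\tau')=F_f(\smat{\tau}{0}{0}{\tau'})$ be the pullback. Following Liu and Young \cite{LY}, the \emph{mass} of the pullback is
\[
N(F_f):=\lan F_f^\circ,F_f^\circ\ran\big/\lan F_f,F_f\ran ,
\]
where both Petersson norms are taken with respect to probability measures. Ichino's pullback formula \cite{Ic} turns this into a first moment of $L$-functions of degree $6$ (see \cite{LY}):
\begin{equation}\label{NL}
N(F_f)=\frac{4\pi^2}{5(k-1)}\cdot\frac{1}{L(3/2,f)L(1,\sym f)}\sum_{g\in B_k}L(1/2,\sym g\times f).
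\end{equation}
All the terms are non-negative. For $k=10,14$ the sum is empty and the pullback vanishes.

\begin{conjecture}[Liu--Young {\cite[\S1.3]{LY}}]\label{conj}
(i) $F_f^\circ\neq0$ for all $k\ge16$ and $f\in B_{2k-2}$. (ii) $N(F_f)\to2$ as $k\to\infty$.
\end{conjecture}

Most of what is known concerns the family of lifts as a whole. Liu and Young showed by a dimension count that $F_f^\circ\ne0$ for at least half (asymptotically) of the $f\in B_{2k-2}$. They also proved that $N(F_f)$ has mean value $2$ over $f$ and $k$, and Blomer, Khan and Young \cite{BKY} removed the average over $k$. Anamby and Das \cite[\S9]{AD2} determined the space spanned by the pullbacks and its $L^\infty$-size. In \cite{AD3} they studied square-free levels, and obtained non-vanishing for a positive proportion of the newforms of prime level. For an individual $f$, the convexity bound gives $N(F_f)\ll k\log k$, and the best bound that we know of is $k^{1-1/210+\epsilon}$, from \cite{AD1}. As explained in \cite[\S9]{AD2}, the weakness of this bound is an obstacle to better sup-norm bounds for pullbacks.

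Our first result settles Conjecture~\ref{conj}(i) apart from finitely many weights.

\begin{thm}\label{thm1}
There is an absolute constant $k_0$ such that $F_f^\circ\neq0$ for every even $k\ge k_0$ and every $f\in B_{2k-2}$. Equivalently, for each such $f$ there is $g\in B_k$ with $L(1/2,\sym g\times f)\ne0$.
\end{thm}

The SK lifts which vanish on the diagonal are those divisible by Igusa's form $\chi_{10}$, and they form a subspace of about half the dimension. The theorem says that for large $k$ this subspace contains no Hecke eigenform. The proof does not give a value for $k_0$.

Next we prove Conjecture~\ref{conj}(ii) on the Generalized Riemann Hypothesis. By GRH we always mean the Riemann Hypothesis for $L(s,\sym f)$, for $L(s,f\otimes\chi_{-D})$ with $-D<0$ a fundamental discriminant, and for $L(s,\sym g\times f)$ with $g\in B_k$.

\begin{thm}\label{thm2}
Assume GRH. There is an absolute constant $\delta>0$ such that for all $f\in B_{2k-2}$,
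\[
N(F_f)=2+O\big((\log k)^{-\delta}\big).
\]
\end{thm}

Applied term by term in \eqref{NL}, GRH only gives $N(F_f)\ll k^\epsilon$. Without any hypothesis we obtain the following.

\begin{thm}\label{thm3}
\textup{(i)} For every $f\in B_{2k-2}$ we have $N(F_f)\ll_\epsilon k^{1/6+\epsilon}$.

\textup{(ii)} As $k\to\infty$,
\[
\frac1{|B_{2k-2}|}\sum_{f\in B_{2k-2}}\big|N(F_f)-2\big|\longrightarrow0 .
\]
In particular, $N(F_f)=2+o(1)$ for all but $o(k)$ of the forms $f\in B_{2k-2}$.
\end{thm}

The mean values in \cite{LY}, \cite{BKY} left open the possibility that a few forms carry almost all the mass, as Liu and Young point out. Part (ii) excludes this.

Let us describe the proofs. All of them work with the Jacobi form $\phi$ of index $1$ attached to $f$, and with its pullback $\phi^\circ(\tau)=\phi(\tau,0)$.

The proof of Theorem~\ref{thm1}, in section~\ref{nonvan}, is $2$-adic. Modulo $2$, the Hecke operator at an odd prime $p$ on the coefficients $c(D)$ of $\phi$ is the square of the usual operator $T_p$, so the theory of Nicolas and Serre \cite{NS1}, \cite{NS2} applies. This observation, and the comparison of different weights through the numbers $D^{-k/2}c(D)$, appear in Jin's recent proof \cite{Ji} of Zagier's conjecture on central values in level one. Our Lemma~\ref{interp} is a power series form of congruences of the kind proved there. For the pullback, a congruence for a single eigenform is not enough, because the lifts of weights $10$ and $14$ do vanish. We instead write down equations, independent of the weight, which every lift with vanishing pullback satisfies. They define a closed subscheme of $\mathbb P^1$ over $\z_2[[W,X,Y]]$, where $W$ records the weight. A computation in characteristic $2$ shows that its image in the base is finite over $\z_2$.

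For Theorems~\ref{thm2} and \ref{thm3} we use the theta decomposition $\phi^\circ=h_0\vartheta_0+h_1\vartheta_1$. The norm of $\phi^\circ$ is then the mass of the half-integral weight forms $h_\nu$, tested against products of two theta functions. Nelson \cite{Ne} exploited a relation of this type, with $g$ fixed rather than $f$. There are three issues.

First, the test functions grow like $(\operatorname{Im}\tau)^{1/2}$, so we need a quantitative bound for the mass in the cusp. This is the content of section~\ref{cusp}, where Theorem~\ref{thm3}(i) is proved.

Second, the weights $L(1,\sym g)$ enter when one passes from $\phi^\circ$ to $F_f^\circ$. So we need the inner products of $\phi^\circ$ with its translates by $\gamma\in\mathrm{SL}_2(\Q)$. In section~\ref{asymp} we show that
\[
\lan\phi^\circ|\gamma,\phi^\circ\ran\approx2\,\lan\phi|\gamma,\phi\ran ,
\]
by a variant of Holowinsky's method \cite{Ho} of unfolding to a low horocycle. The constant $2$ in the conjecture arises here, from the two solutions $r'=\pm r$ of $r'^2=r^2$.

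Third, the error in this formula involves shifted convolution sums of the $c(D)$. On GRH these are bounded by Soundararajan's method \cite{So}, as in the proofs of mass equidistribution on GRH by Lester and Radziwi\l\l\ \cite{LR} for half-integral weight and by J\"a\"asaari, Lester and Saha \cite{JLS} for SK lifts. This is done in section~\ref{moments}. The unconditional treatment on average over $f$ is in section~\ref{average}.

We close the introduction with some questions which remain open.

(i) One would like to have $k_0=16$ in Theorem~\ref{thm1}. A natural approach is to compute the power series of Lemma~\ref{interp} to higher $2$-adic precision.

(ii) By section~\ref{cusp}, the bound $N(F_f)\ll k^\epsilon$ would follow from the estimate $\sum_{D\le X}L(1/2,f\otimes\chi_{-D})\ll (kX)^{1/2+\epsilon}$ for $X\le k$. We cannot prove this for every $f$.

(iii) It would be interesting to have analogues of these results in the level aspect, where conjectures are formulated in \cite{AD3}.

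\section{Notation and setting}\label{prelim}
We write $\tau=u+iv$, $z=x+iy$, $e(\tau)=e^{2\pi i\tau}=q$, and $d(n)$ for the divisor function. The letter $\epsilon$ stands for an arbitrarily small positive number, on which implied constants may depend. The Fourier coefficients of $f\in B_{2k-2}$ are $a_f(n)=n^{k-3/2}\lambda_f(n)$, and $\lambda_g(n)$ is normalised in the same way, so that $|\lambda_f(n)|,|\lambda_g(n)|\le d(n)$. We have $L(3/2,f)\asymp1$, and by \cite{HL} and its appendix,
\begin{equation}\label{L1}
(\log k)^{-1}\ll L(1,\sym f),\ L(1,\sym g)\ll(\log k)^3 .
\end{equation}
Put $\omega_g=2\pi^2/((k-1)L(1,\sym g))$. For $n\le k$ the Petersson formula gives
\begin{equation}\label{pet}
\sum_{g\in B_k}\omega_g\lambda_g(n)=\delta_{n,1}+O(e^{-k}),\qquad \sum_{g\in B_k}\omega_g\lambda_g(n)^2\ll1 .
\end{equation}

\subsection{Jacobi forms and SK lifts}
Our reference is \cite{EZ}. To $f\in B_{2k-2}$ corresponds a Hecke eigenform $\phi=\phi_f\in J_{k,1}^{cusp}$, unique up to a scalar:
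\[
\phi(\tau,z)=\sum_{n,r}c(4n-r^2)e(n\tau+rz)=\sum_{\nu=0,1}h_\nu(\tau)\vartheta_\nu(\tau,z).
\]
Here $c(D)=0$ unless $D$ is a positive integer with $D\equiv0,3 \bmod 4$, and
\[
h_\nu(\tau)=\sum_{D\equiv-\nu\ (4)}c(D)e(D\tau/4),\qquad \vartheta_\nu(\tau,z)=\sum_{r\equiv\nu\ (2)}e(r^2\tau/4+rz).
\]
We write $\vartheta_\nu(\tau)=\vartheta_\nu(\tau,0)$. The series $\sum c(D)q^D$ is a cusp form of weight $k-1/2$ on $\Gamma_0(4)$. For every prime $p$, including $p=2$, and every $D\equiv0,3\bmod4$,
\begin{equation}\label{hecke}
c(p^2D)+\leg{-D}{p}p^{k-2}c(D)+p^{2k-3}c(D/p^2)=a_f(p)c(D).
\end{equation}
The lift is $F_f=\sum_{m\ge1}(V_m\phi)(\tau,z)e(m\tau')$. At $z=0$ the operator $V_m$ becomes the $m$-th Hecke operator on $S_k$. Hence
\begin{equation}\label{pull}
\phi^\circ=\sum_{g\in B_k}c_g\,g\quad\Longrightarrow\quad F_f^\circ(\tau,\tau')=\sum_{g\in B_k}c_g\,g(\tau)g(\tau').
\end{equation}
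In particular $F_f^\circ=0$ if and only if $\phi^\circ=0$.

\subsection{Petersson norms}
If a function $G$ on $\h$ is invariant under a congruence subgroup, $\E(G)$ denotes its mean value over a fundamental domain with respect to $du\,dv/v^2$. This is unchanged when $G$ is translated by an element of $\mathrm{SL}_2(\Q)$. For forms of weight $k$ we put $\lan g,g'\ran=\E(v^kg\overline{g'})$. For Jacobi forms of weight $k$ and index $1$ on congruence subgroups of the Jacobi group, $\lan\phi,\phi'\ran$ is obtained by taking the mean value of $v^ke^{-4\pi y^2/v}\phi\overline{\phi'}$ in $z$ and then applying $\E$. With these normalisations, the formulas of Rankin and of Kohnen--Skoruppa \cite{KS} read
\[
\lan g,g\ran=\frac{\Gamma(k)}{(4\pi)^k}\frac{L(1,\sym g)}{\zeta(2)},\qquad 
\lan F_f,F_f\ran=\frac{\Gamma(k)}{(4\pi)^k}\frac{\zeta(2)}{\zeta(4)}L(3/2,f)\lan\phi,\phi\ran .
\]
Except in section~\ref{nonvan}, we assume that $\lan\phi,\phi\ran=1$, and we put $w_g=w_{g,f}:=|c_g|^2\lan g,g\ran$. Then $\sum_gw_g=\lan\phi^\circ,\phi^\circ\ran$, and \eqref{pull} gives
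\begin{equation}\label{Nw}
N(F_f)=\frac{\zeta(4)}{\zeta(2)^2L(3/2,f)}\sum_{g\in B_k}w_g\,L(1,\sym g).
\end{equation}
Ichino's formula \cite[Theorem~2.1]{Ic} states that
\begin{equation}\label{ichino}
w_g=\omega_g\,L(1/2,\sym g\times f)\big/L(1,\sym f).
\end{equation}

\subsection{Normalised Fourier coefficients}
Define $b(D)=b_f(D)$ by
\[
c(D)=\Gamma(k-1/2)^{-1/2}(\pi D)^{k/2-3/4}\,b(D).
\]
Then \eqref{hecke} becomes
\begin{equation}\label{heckeb}
b(p^2D)+\leg{-D}{p}p^{-1/2}b(D)+b(D/p^2)=\lambda_f(p)b(D).
\end{equation}
If $-D$ is a fundamental discriminant, the Kohnen--Zagier formula \cite{KZ} and \eqref{heckeb} give
\begin{equation}\label{KZ}
|b(D)|^2\asymp\frac{L(1/2,f\otimes\chi_{-D})}{L(1,\sym f)},\qquad |b(Dm^2)|\le d(m)^2|b(D)| .
\end{equation}

\section{Non-vanishing of the pullbacks}\label{nonvan}
In this section we prove Theorem~\ref{thm1}. We scale each $\phi_f$ to have algebraic coefficients and fix an embedding $\overline\Q\subset\overline\Q_2$.

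\subsection{Modular forms modulo \texorpdfstring{$2$}{2}}
Let $\psi(t)=\sum_{i\ge0}t^{i(i+1)/2}\in\F_2[[t]]$. The reduction of the discriminant function is $\Delta=q\psi(q^8)$, and the modular forms of level one modulo $2$ form the ring $\F_2[\Delta]$. For odd $p$, the operator $T_p$ acts on coefficients by $a(n)\mapsto a(pn)+a(n/p)$. For odd $j$, let $\mc F_j$ be the span of the $\Delta^n$ with $n\equiv j\bmod 8$. It consists of the elements of $\F_2[\Delta]$ supported on exponents $\equiv j\bmod8$.

We use the following results of Nicolas and Serre (see \cite[Th\'eor\`eme~6.1]{NS2} and the examples after it). The operators $T_3,T_5$ are locally nilpotent on $\F_2[\Delta]$. For $j\in\{1,3,5,7\}$, the common kernel of $T_3^2$ and $T_5^2$ on $\mc F_j$ is spanned by $\Delta^j$. We also need the values
\begin{equation}\label{table}
\begin{array}{c|cccc}
 &\Delta^{11}&\Delta^{19}&\Delta^{15}&\Delta^{23}\\ \hline
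T_3^2&\Delta^3&\Delta^3&\Delta^7&0\\
T_5^2&0&\Delta^3&0&\Delta^7
\end{array}
\end{equation}
They follow from the recursions of \cite{NS1},
\begin{align*}
T_3\Delta^n&=\Delta\,T_3\Delta^{n-3}+\Delta^4\,T_3\Delta^{n-4},\\
T_5\Delta^n&=\Delta^2\,T_5\Delta^{n-2}+\Delta^4\,T_5\Delta^{n-4}+\Delta\,T_5\Delta^{n-5}+\Delta^6\,T_5\Delta^{n-6},
\end{align*}
with $T_p\Delta^n=0$ for $n<p$ and $T_p\Delta^p=\Delta$.

\subsection{Interpolation of the Fourier coefficients}
For $f\in B_{2k-2}$ put
\[
W_f=3^{-k}-1,\qquad X_f=3^{-k}a_f(3),\qquad Y_f=5^{-k}a_f(5).
\]
These have $2$-adic absolute value less than $1$. For $X_f$ and $Y_f$ this follows from the nilpotence of $T_3$ and $T_5$.

\begin{lem}\label{interp}
Let $j\in\{3,7\}$. There are power series $t_D\in\z_2[[X,Y]]$, for positive $D\equiv j\bmod8$, such that $t_j=1$ and
\[
c(D)=(D/j)^{k/2}\,t_D(X_f,Y_f)\,c(j)
\]
for every even $k$ and every $f\in B_{2k-2}$. Modulo $2$ and $(X,Y)^2$ they satisfy
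\[
\sum_{D\equiv3\,(8)}t_Dq^D\equiv\Delta^3+(X+Y)\Delta^{11}+Y\Delta^{19},\qquad
\sum_{D\equiv7\,(8)}t_Dq^D\equiv\Delta^7+X\Delta^{15}+Y\Delta^{23}.
\]
\end{lem}

\begin{proof}
The space $J_{k,1}^{cusp}$ has a basis of forms with integral coefficients. To each $\phi$ in their $\Q$-span we attach $\phi^*=\sum_{D\equiv j\,(8)}D^{-k/2}c(D)q^D$. Let $V$ be the $\Q$-span of the $\phi^*$, for all even weights $k$ together. Let $\Lambda\subset V$ consist of the series with $2$-integral coefficients. Then $\Lambda/2\Lambda$ embeds in $\F_2[[q]]$.

We claim that $\Lambda/2\Lambda\subset\mc F_j$. We use Serre's $2$-adic modular forms of level one (\cite[\S\S1--3]{Se1}, \cite[\S5]{Se2}). Modular forms of even weight on $\Gamma_0(2^r)$ with rational coefficients are such forms, and so are the series $E_2(2^r\tau)$, of weight $2$. The operator $\partial=q\,d/dq$ raises the weight by $2$. A $2$-adic form with integral coefficients reduces into $\F_2[\Delta]$.

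Let $\theta=\sum_{n\in\z}q^{n^2}=\eta(2\tau)^5\eta(\tau)^{-2}\eta(4\tau)^{-2}$. Then $\partial\theta/\theta$ is a $2$-adic form of weight $2$. Put $h=\sum_{D\equiv j\,(8)}c(D)q^D$. It is a combination of twists of $\sum c(D)q^D$ by characters modulo $8$, so $\theta h\in S_k(\Gamma_0(64))$. Hence $\theta\,\partial^mh=(\partial-\partial\theta/\theta)^m(\theta h)$ is a $2$-adic form of weight $k+2m$. Take $m=2^N-k/2$. The weight is then $2^{N+1}$, independently of $k$, and $\partial^mh\to\phi^*$ uniformly in the coefficients as $N\to\infty$. So for any $H\in\Lambda$, the series $\theta H$ is congruent modulo $2$ to a $2$-adic modular form. Since $\theta\equiv1 \bmod 2$, the claim follows.

For $p=3,5$, let $\mf T_p$ be the operator on coefficients
\[
a(D)\mapsto a(p^2D)+\leg{-D}{p}p^{-2}a(D)+p^{-3}a(D/p^2).
\]
Under $\phi\mapsto\phi^*$ it corresponds to $p^{-k}$ times the Hecke operator in \eqref{hecke}. So it preserves $\Lambda$, and its reduction is $T_p^2$. Each $H\in\Lambda$ lies in a finite-dimensional stable subspace $V'\subset V$, and the $\mf T_p$ are nilpotent modulo $2$ on the lattice $V'\cap\Lambda$. Therefore $t(\mf T_3,\mf T_5)H$ converges for every $t\in\z_2[[X,Y]]$.

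Let $\kappa_D$ be the functional which takes the $D$-th coefficient. The dual of $\mc F_j$ is a compact $\F_2[[X,Y]]$-module, with $X,Y$ acting through $T_3^2,T_5^2$. Its quotient by $(X,Y)$ is dual to $\F_2\Delta^j$, so by Nakayama's lemma it is generated by $\kappa_j$. Now let $\kappa\colon\Lambda\to\z_2$ be linear. Its reduction extends to $\mc F_j$. So there is $t\in\z_2[[X,Y]]$ such that $\frac12(\kappa-\kappa_j\circ t(\mf T_3,\mf T_5))$ again maps $\Lambda$ to $\z_2$. Iterating, we can write $\kappa$ exactly as $\kappa_j$ composed with a power series. In particular
\[
\kappa_D=\kappa_j\circ t_D(\mf T_3,\mf T_5)\quad\text{on }\Lambda .
\]
At the first step we take $\kappa_D$ itself as the extension, so that $\kappa_D=\kappa_j\circ t_D(T_3^2,T_5^2)$ on all of $\mc F_j$. Evaluating this at $\Delta^j,\Delta^{j+8},\Delta^{j+16}$ and using \eqref{table} gives the stated congruences. Finally, $\phi_f^*$ is a $\overline\Q$-linear combination of elements of $\Lambda$, on which $\mf T_3,\mf T_5$ act by $X_f,Y_f$. This gives the formula for $c(D)$.
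\end{proof}

The factor $(D/j)^{k/2}$ can be interpolated too. Let $R=\z_2[[W,X,Y]]$ and $\xi=1+W$. Any $a\in1+8\z_2$ is of the form $9^{-\ell}$ with $\ell\in\z_2$. We put $[a]=\xi^\ell\in R$, and this takes the value $a^{k/2}$ at $W=W_f$. Since $a\equiv1-8\ell\bmod32$, we have
\begin{equation}\label{weights}
[9]=\xi^{-1},\qquad [25]\equiv\xi,\qquad[(8m+j)/j]\equiv\xi^m\qquad \bmod (2,W^4).
\end{equation}

\subsection{Equations for a vanishing pullback}
Suppose that $\phi_f^\circ=0$, that is, $\sum_rc(4n-r^2)=0$ for all $n$. With $a(n):=-c(4n)/2$, this says that
\begin{equation}\label{rec}
a(n)+2\sum_{s\ge1}a(n-s^2)=\sum_{r>0\text{ odd}}c(4n-r^2).
\end{equation}
In particular $a(1)=c(3)$. Let $x_3,x_7$ be indeterminates. In \eqref{rec}, replace $c(D)$ by $[D/j]\,t_D\,x_j$ for $D\equiv j\bmod 8$. The recursion then defines linear forms $\mf a(n)\in Rx_3+Rx_7$, which do not depend on $k$ or $f$. By Lemma~\ref{interp}, $\mf a(n)$ takes the value $a(n)$ at the point
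\[
P_f:=\big(W_f,X_f,Y_f;\ c(3),c(7)\big).
\]
Also $(c(3),c(7))\ne(0,0)$, since otherwise all the coefficients of $\phi_f$ would vanish.

By \eqref{hecke} with $p=3,5$ and $D=4,8$, the point $P_f$ satisfies, for $n=1,2$,
\begin{equation}\label{E}
\mf a(9n)=[9]\Big(X-\tfrac19\leg{-4n}{3}\Big)\mf a(n),\qquad 
\mf a(25n)=[25]\Big(Y-\tfrac1{25}\leg{-4n}{5}\Big)\mf a(n).
\end{equation}
For $p=2$ and $D=4,8,3,7$, the relation \eqref{hecke} gives $a(4)=a_f(2)a(1)$, $a(8)=a_f(2)a(2)$ and
\[
-2a(3)=\big(a_f(2)+2^{k-2}\big)a(1),\qquad -2a(7)=\big(a_f(2)-2^{k-2}\big)c(7).
\]
We eliminate $a_f(2)$ and $2^{k-2}$, for which we have no interpolation. It follows that $P_f$ satisfies
\begin{equation}\label{Q}
\mf a(1)\mf a(8)=\mf a(2)\mf a(4),\qquad \mf a(1)\mf a(7)=-\big(\mf a(3)+\mf a(4)\big)x_7 .
\end{equation}
For example, when $k=10$ we have $c(7)=-16$, and $a(1),a(2),a(3),a(4),a(7),a(8)$ are $1$, $-18$, $136$, $-528$, $-6272$, $9504$.

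\begin{prop}\label{char2}
Let $\mathfrak p$ be a prime ideal of $R$ containing $2$. Suppose that \eqref{E} and \eqref{Q} have a solution $(x_3,x_7)\neq(0,0)$ in a field containing $R/\mathfrak p$. Then $\mathfrak p=(2,W,X,Y)$.
\end{prop}

\begin{proof}
We work in the local domain $R/\mathfrak p$, with maximal ideal $\mathfrak m=(W,X,Y)$, and must show that $\mathfrak m=0$. For odd $r$, the number $4n-r^2$ is $3$ or $7$ modulo $8$ according as $n$ is odd or even. So in characteristic $2$ we have $\mf a(n)=\alpha_nx_3$ for odd $n$ and $\mf a(n)=\alpha_nx_7$ for even $n$, with $\alpha_n\in R/\mathfrak p$ and $\alpha_1=\alpha_2=1$. Put $J=(W^4)+(X,Y)^2$. By \eqref{rec}, \eqref{weights} and Lemma~\ref{interp},
\begin{equation}\label{gen}
\sum_{i\ge0}\alpha_{2i+1}t^i\equiv\psi(t)\,G_3(\xi t),\qquad \sum_{i\ge0}\alpha_{2i+2}t^i\equiv\psi(t)\,G_7(\xi t)\qquad\bmod J,
\end{equation}
where
\[
G_3(t)=\psi^3+(X+Y)t\psi^{11}+Yt^2\psi^{19},\qquad G_7(t)=\psi^7+Xt\psi^{15}+Yt^2\psi^{23}.
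\]
From $\psi^3=\psi(t)\psi(t^2)$ and $\psi^7=\psi^3\cdot\psi(t^4)$ we find
\begin{align*}
\psi^3&=1+t+t^2+t^5+t^7+t^8+t^9+t^{10}+t^{12}+O(t^{13}),\\
\psi^7&=1+t+t^2+t^4+t^6+t^7+t^8+O(t^9).
\end{align*}
Hence, modulo $J$,
\begin{equation}\label{small}
\begin{aligned}
\alpha_3&\equiv1+\xi(1+X+Y), &\qquad \alpha_7&\equiv1+\xi^2(1+X)+\xi^3X,\\
\alpha_4&\equiv1+\xi(1+X), &\alpha_8&\equiv1+\xi^2(1+X+Y)+\xi^3(X+Y).
\end{aligned}
\end{equation}
Modulo $J'=(W^4)+\mathfrak m\cdot(X,Y)$, we may put $\xi=1$ in the terms of \eqref{gen} which involve $X$ or $Y$. These terms are then multiples of $t\psi^{12}$, $t^2\psi^{20}$, $t\psi^{16}$, $t^2\psi^{24}$, in which no exponent is divisible by $4$. Therefore
\begin{equation}\label{large}
\alpha_9\equiv\xi,\qquad\alpha_{25}\equiv\xi^2+\xi^9+\xi^{12},\qquad\alpha_{18}\equiv\xi^2+\xi^7+\xi^8\qquad\bmod J'.
\end{equation}
In the same way, $\alpha_{50}$ is congruent modulo $(W)+J'$ to the coefficient of $t^{24}$ in $\psi^8$, which is $1$.

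\emph{The case $x_3=0$.} We compute modulo $\mathfrak m^2$. The first equation in \eqref{E} with $n=2$ gives $\alpha_{18}=\xi^{-1}(1+X)$. By \eqref{large} this reads $1+W\equiv1+W+X$, so $X\in\mathfrak m^2$. The first equation in \eqref{Q} gives $\alpha_4=0$, so $W+X\in\mathfrak m^2$ and $W\in\mathfrak m^2$. Finally $\alpha_{50}=[25](1+Y)$ gives $Y\in\mathfrak m^2$. Thus $\mathfrak m=\mathfrak m^2$, and $\mathfrak m=0$ by Nakayama's lemma.

\emph{The case $x_3\ne0$.} By \eqref{E} with $n=1$ and \eqref{large},
\[
\xi\equiv\xi^{-1}(1+X),\qquad 1+\xi+\xi^2\equiv\xi(1+Y)\qquad\bmod J'.
\]
So $X\equiv\xi Y\equiv W^2 \bmod J'$. Nakayama's lemma gives $(X,Y)\subset(W^2)$. It follows that $\mathfrak m=(W)$, $J=(W^4)$ and $X\equiv Y\equiv W^2\bmod W^3$. Now \eqref{small} becomes
\[
\alpha_3\equiv W,\quad \alpha_4\equiv W+W^2\quad\bmod W^3;\qquad \alpha_7\equiv W^2+W^3,\quad\alpha_8\equiv W^2\quad\bmod W^4 .
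\]
With $\beta=x_7/x_3$, the equations \eqref{Q} are
\[
\alpha_8\beta=\alpha_4\beta^2,\qquad\alpha_7=(\alpha_3+\alpha_4\beta)\beta .
\]
If $\beta=0$, then $\alpha_7=0$. If $\beta\neq0$, then $\alpha_4\beta=\alpha_8$, and so
\[
0=\alpha_4\alpha_7+(\alpha_3+\alpha_8)\alpha_8\equiv W^3+(W^3+W^4)=W^4\qquad\bmod W^5 .
\]
In both cases a power of $W$ times a unit is zero. Since $R/\mathfrak p$ is a domain, $W=0$ and $\mathfrak m=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
The equations \eqref{E} and \eqref{Q} are homogeneous in $(x_3,x_7)$, so they define a closed subscheme of $\mathbb P^1_R$. Since $\mathbb P^1_R\to\operatorname{Spec}R$ is proper, the image of this subscheme is closed. Write it as $V(I)$ for an ideal $I\subset R$. By Proposition~\ref{char2}, the only prime containing $I$ and $2$ is the maximal ideal. Hence $R/(I,2)$ is finite. As $R/I$ is $2$-adically complete, it is a finitely generated $\z_2$-module. So $I$ contains a monic polynomial $\Pi(W)\in\z_2[W]$.

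If $F_f^\circ=0$, then $P_f$ is a $\overline\Q_2$-point of the subscheme, and therefore $\Pi(3^{-k}-1)=0$. This holds for only finitely many $k$. The statement on $L$-values follows from \eqref{NL}. \qed

\section{The mass in the cusp and an upper bound}\label{cusp}
From now on $X$ and $Y$ denote real parameters. Let $\hgt(\tau)=\max_{\gamma\in\Gamma_1}\operatorname{Im}\gamma\tau$. The functions
\[
\mc H=v^{k-1/2}(|h_0|^2+|h_1|^2),\qquad \Theta=v^{1/2}(|\vartheta_0|^2+|\vartheta_1|^2)
\]
are $\Gamma_1$-invariant. We have $\E(\mc H)=2\lan\phi,\phi\ran=2$, $\Theta\ll\hgt^{1/2}$ and $v^k|\phi^\circ|^2\le\mc H\Theta$. Put
\[
\mc T(Y)=\E\big(\mc H\,\hgt^{1/2}\,\mf 1_{\hgt>Y}\big),\qquad\mc T=\E\big(\mc H\,\hgt^{1/2}\big).
\]
Then
\begin{equation}\label{wT}
\sum_gw_g\ll\mc T,\qquad 1\le\mc T\le2+\mc T(1).
\end{equation}

\begin{lem}\label{tail}
For $X,Y\ge1$,
\[
\sum_{D\le X}|b(D)|^2\ll X+k,\qquad\mc T(Y)\ll k^{-1/2}\sum_{D\le k/Y}\frac{|b(D)|^2}{D^{1/2}}+e^{-k/5}.
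\]
\end{lem}

\begin{proof}
For $\sigma\in\{0,1/2\}$ and any $Y>0$, Parseval's identity gives
\[
\int_Y^\infty\!\!\int_0^1\mc H\,v^\sigma\,\frac{du\,dv}{v^2}=\sum_D\frac{|b(D)|^2}{(\pi D)^\sigma}\,\frac{\Gamma(k-3/2+\sigma,\pi DY)}{\Gamma(k-1/2)} .
\]
For $2\le a\le k$, the incomplete gamma function satisfies $\Gamma(a,t)\ge\Gamma(a)/2$ when $t\le a/2$, and
\begin{equation}\label{gam}
\Gamma(a,\pi t)\le2^ae^{-\pi t/2}\Gamma(a)\le e^{-t/2}\Gamma(a)\qquad(t\ge k).
\end{equation}
The region of integration covers $\Gamma_1\backslash\h$ at most $O(1+1/Y)$ times. Taking $\sigma=0$ and $Y=k/(10X)$ gives the first bound. For the second, take $\sigma=1/2$, and estimate the terms with $D>k/Y$ by \eqref{gam} and the first bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}\textup{(i)}]
For $1\le X\le k$, let $S(X)$ be the sum of $|b(D)|^2$ over $D\le X$ with $-D$ fundamental. By \eqref{L1}, \eqref{Nw}, \eqref{KZ}, \eqref{wT} and Lemma~\ref{tail},
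\[
N(F_f)\ll k^\epsilon\Big(1+\max_{X\le k}\frac{S(X)}{(kX)^{1/2}}\Big).
\]
We bound $S(X)$ in two ways. The approximate functional equation of $L(1/2,f\otimes\chi_{-D})$ has length at most $(kX)^{1+\epsilon}$. So Heath-Brown's quadratic large sieve \cite{HB} gives $\sum_{D\le X}L(1/2,f\otimes\chi_{-D})^2\ll(kX)^{1+\epsilon}$, the sum being over fundamental $-D$. By \eqref{KZ} and the Cauchy--Schwarz inequality, $S(X)\ll Xk^{1/2+\epsilon}$.

For large $X$ we amplify, in the manner of \cite{IS}. By \eqref{heckeb}, $b(D)=\lambda_f(p)b(Dp^2)-b(Dp^4)$, and hence
\[
|b(D)|^2\le5\big(|b(Dp^2)|^2+|b(Dp^4)|^2\big).
\]
Sum this over fundamental $-D$ with $D\le X$ and over primes $p\le2(k/X)^{1/4}$. The integers $Dp^2$, $Dp^4$ are distinct and at most $16k$, so the right side is $O(k)$ by Lemma~\ref{tail}. Thus $S(X)\ll k^{3/4+\epsilon}X^{1/4}$. Together, the two bounds give
\[
S(X)(kX)^{-1/2}\ll k^\epsilon\min\big(X^{1/2},(k/X)^{1/4}\big)\le k^{1/6+\epsilon}.\qedhere
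\]
\end{proof}

\section{An asymptotic formula for the mass}\label{asymp}
The results of this section are unconditional, and hold for every $f\in B_{2k-2}$.

\subsection{Averages over low horocycles}
Let $M\ge3$, $T\ge1$ and $0<\eta\le1$. Write $\A(G)$ for the mean value of $G$, with respect to $du\,dv/v^2$, over the strip
\[
\mc R=\{0\le u\le M,\ 1/T\le v\le(1+\eta)/T\}.
\]

\begin{lem}\label{horo}
Let $G$ be $\Gamma(M)$-invariant with $\E(|G|)<\infty$. Then $\A(G)\to\E(G)$ as $T\to\infty$, and
\[
\A(G)-\E(G)\ll M^2\eta^{-1}T^{-1/3}\,\E\big(|G|\,\hgt^{1/2}\big).
\]
\end{lem}

\begin{proof}
Folding gives $\A(G)=\E(GK)$, where
\[
K(\tau)=\frac{\mathrm{vol}(\Gamma(M)\backslash\h)}{\mathrm{vol}(\mc R)}\,\#\Big\{(c,d)\equiv(0,1)\ (M):\ \gcd(c,d)=1,\ \frac T{1+\eta}\le\frac{|c\tau+d|^2}{v}\le T\Big\}.
\]
Here $\mathrm{vol}(\Gamma(M)\backslash\h)=\frac\pi6M^3\prod_{p|M}(1-p^{-2})$, so the ratio of volumes is $O(M^2/(\eta T))$. We are counting primitive vectors of a lattice of covolume $1$, with shortest vector of length $\hgt^{-1/2}$, in an annulus of area $\pi\,\mathrm{vol}(\mc R)/M$. The directions of these vectors are separated by at least $1/T$, so $K\ll M^2/\eta$.

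Now let $\hgt\le T$. We remove the condition $\gcd(c,d)=1$ by M\"obius inversion, in which only divisors $m\le(T\,\hgt)^{1/2}$ prime to $M$ occur. For each $m$ the number of points is the area divided by $(mM)^2$, up to $O((T\,\hgt)^{1/2}/m)$. Since $\sum_{(m,M)=1}\mu(m)m^{-2}=6\pi^{-2}\prod_{p|M}(1-p^{-2})^{-1}$, we obtain
\[
K=1+O\big(M^2\eta^{-1}T^{-1/3}\hgt^{1/2}\big).
\]
For $\hgt>T$ this follows from $K\ll M^2/\eta$. This proves the bound, and the limit follows by dominated convergence.
\end{proof}

\subsection{Translates of the pullback}
Define
\[
\mc C(X)=\frac1k\sum_{1\le\ell\le X}\ \sum_{D\le kX}|b(D)b(D+\ell)| .
\]

\begin{prop}\label{key}
There is an absolute constant $A\ge1$ with the following property. Let $2\le Y\le\log k$, let $n\le Y$ be a positive integer and let $\gamma=\smat{1}{1/n}{0}{1}$. Then
\[
\lan\phi^\circ|\gamma,\phi^\circ\ran=2\lan\phi|\gamma,\phi\ran+O(\mc E(Y)),
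\]
where
\[
\mc E(Y):=\big(\mc T\cdot\mc T(Y)\big)^{1/2}+\mc T\,Y^{-1/4}+Y^A\,\mc C(Y^A).
\]
\end{prop}

\begin{proof}
For $\nu,\nu'\in\{0,1\}$ put
\[
H_{\nu\nu'}=v^{k-1/2}h_\nu(\gamma\tau)\overline{h_{\nu'}(\tau)},\qquad \Psi_{\nu\nu'}=v^{1/2}\vartheta_\nu(\gamma\tau)\overline{\vartheta_{\nu'}(\tau)},
\]
so that $\lan\phi^\circ|\gamma,\phi^\circ\ran=\sum_{\nu,\nu'}\E(H_{\nu\nu'}\Psi_{\nu\nu'})$. Let $M=16n^2$. Conjugation by $\gamma$ maps $\Gamma(M)$ into $\Gamma(4)$. It changes the bottom row $(c,d)$ to $(c,d-c/n)$, which does not change the theta multiplier. So $H_{\nu\nu'}$ and $\Psi_{\nu\nu'}$ are $\Gamma(M)$-invariant.

\emph{The main term.} Let $G_\nu$ be the mean value of $e(r^2/4n)$ over $r\equiv\nu\bmod2$. Averaging $\Psi_{\nu\nu'}$ over $u$ leaves the pairs of indices with $r'=\pm r$, and gives
\[
2\delta_{\nu\nu'}\,v^{1/2}\sum_{r\equiv\nu\ (2)}e(r^2/4n)e^{-\pi r^2v}+O(v^{1/2}).
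\]
Letting $v\to0$, we get $\E(\Psi_{\nu\nu'})=\delta_{\nu\nu'}G_\nu$ by Lemma~\ref{horo}. On the other hand, averaging $v^{1/2}e^{-4\pi y^2/v}\vartheta_\nu(\gamma\tau,z)\overline{\vartheta_{\nu'}(\tau,z)}$ over $x$ leaves only $r'=r$, and gives
\[
\delta_{\nu\nu'}\,v^{1/2}\sum_{r\equiv\nu\ (2)}e(r^2/4n)e^{-\pi v(r+2y/v)^2}.
\]
The mean value of this in $y$ is $\frac12\delta_{\nu\nu'}G_\nu$. Hence
\[
\sum_{\nu,\nu'}\E(H_{\nu\nu'})\,\E(\Psi_{\nu\nu'})=2\lan\phi|\gamma,\phi\ran .
\]
Fix $\nu,\nu'$ and write $H=H_{\nu\nu'}$, $\Psi_0=\Psi_{\nu\nu'}$. It remains to prove that
\begin{equation}\label{decouple}
\E(H\Psi_0)=\E(H)\E(\Psi_0)+O(\mc E(Y)).
\end{equation}

\emph{Truncation.} Let $\Psi=\Psi_0\cdot\rho(\hgt/Y)$, where $\rho$ is $1$ on $[0,1]$, linear on $[1,2]$ and $0$ on $[2,\infty)$. We have $|H|^2\le\mc H\cdot(\mc H\circ\gamma)$ and $|\Psi_0|^2\le\Theta\cdot(\Theta\circ\gamma)$. So the Cauchy--Schwarz inequality gives $\E(|H|),\E(|\Psi_0|)\ll1$ and
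\begin{equation}\label{trunc}
\E\big(H(\Psi_0-\Psi)\big)\ll\big(\mc T\cdot\mc T(Y)\big)^{1/2},\qquad\E(\Psi_0-\Psi)\ll Y^{-1/4}.
\end{equation}
The ratio $\hgt(\gamma\tau)/\hgt(\tau)$ lies between $n^{-2}$ and $n^2$. Therefore $\E(|H|\,\hgt^{1/2})\ll Y\mc T$. Moreover, $(v^{1/4}\vartheta_\nu)_\nu$ is a fixed vector-valued automorphic form, so its covariant derivatives are $\ll\hgt^{O(1)}$. Hence $\Psi$ and its Lipschitz constant for the hyperbolic metric are $O(B)$, where $B$ is a fixed power of $Y$.

\emph{Unfolding.} Put $\eta=1/(BY)$ and let $T$ be a sufficiently large fixed power of $Y$. By Lemma~\ref{horo}, $\A(G)=\E(G)+O(\mc T/Y)$ for $G=H\Psi$, $H$ and $|H|$, and $\A(\Psi)=\E(\Psi)+O(1/Y)$.

The function $u\mapsto\Psi(u+i/T)$ has period $M$ and Lipschitz constant $O(BT)$. Let $P(u)=\sum_{|m|\le L}P_me(mu/M)$ be its Fej\'er mean, where $L$ is a sufficiently large fixed power of $Y$. Then $P_m\ll B$, and $\Psi=P+O(1/Y)$ on all of $\mc R$ by the choice of $\eta$. It follows that $P_0=\E(\Psi_0)+O(Y^{-1/4})$, and
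\begin{equation}\label{modes}
\E(H\Psi)=\E(H)\E(\Psi_0)+O\Big(\mc T\,Y^{-1/4}+B\sum_{0<|m|\le L}\big|\A\big(H\,e(mu/M)\big)\big|\Big).
\end{equation}
Insert the Fourier expansions of $h_\nu$ and $h_{\nu'}$. The integral over $u$ selects the pairs $D,D'$ with $D'-D=4m/M$. We take absolute values, extend the integral over $v$ to $[1/T,\infty)$, and use $(DD')^{1/2}\le(D+D')/2$ and $\eta T\ge1$. The sum over $m$ in \eqref{modes} is then
\[
\ll\sum_{1\le\ell\le L}\sum_D|b(D)b(D+\ell)|\,\frac{\Gamma(k-3/2,\pi D/T)}{\Gamma(k-1/2)}\ll\mc C(L+T)+e^{-k/5}.
\]
Here the terms with $D>kT$ were estimated by \eqref{gam} and Lemma~\ref{tail}. Together with \eqref{trunc}, this proves \eqref{decouple}.
\end{proof}

\subsection{Inserting the weights}
We have $L(s,\sym g)=\zeta(2s)\sum\lambda_g(n^2)n^{-s}$. Put
\[
R_Q(g)=L(1,\sym g)-\zeta(2)\sum_{n\le Q}\frac{\lambda_g(n^2)}n .
\]

\begin{prop}\label{formula}
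For $2\le Q\le Y\le\log k$,
\[
N(F_f)=2+O\Big(Q^{-1/4}+Q^2\mc E(Y)+\sum_{g\in B_k}w_g|R_Q(g)|\Big).
\]
\end{prop}

\begin{proof}
Let $n\le Q$. Let $\sigma$ run over the integral matrices of determinant $n^2$ modulo $\Gamma_1$ on the left, and let it act as $\sigma/n\in\mathrm{SL}_2(\Q)$. There are $O(n^3)$ such cosets, and $\sum_\sigma g|\sigma=n\lambda_g(n^2)g$. By elementary divisors, $\sigma/n\in\Gamma_1\smat{1}{1/n'}{0}{1}\Gamma_1$ for some $n'|n$. Both inner products in Proposition~\ref{key} depend only on the double coset. So
\[
n\sum_gw_g\lambda_g(n^2)=\sum_\sigma\lan\phi^\circ|\sigma,\phi^\circ\ran=2\sum_\sigma\lan\phi|\sigma,\phi\ran+O(n^3\mc E(Y)).
\]
The $n$-th Hecke operator on $J_{k,1}$ is $n^{k-4}\sum'_\sigma\sum_{\mf x\in(\z/n\z)^2}\phi|\sigma|\mf x$, where $\sum'$ is restricted to those $\sigma$ whose content (the gcd of the entries) is a square \cite[\S4]{EZ}. It multiplies $\phi$ by $a_f(n)$. Since $\lan\phi|\sigma|\mf x,\phi\ran=\lan\phi|\sigma,\phi\ran$, we get $\sum'_\sigma\lan\phi|\sigma,\phi\ran=n^{1/2}\lambda_f(n)$. Every $\sigma$ is uniquely a square-free integer $n_1|n$ times a matrix of square content. Therefore
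\[
\sum_gw_g\lambda_g(n^2)=2\sum_{n_1n_2=n}\frac{\mu(n_1)^2}{n_1}\frac{\lambda_f(n_2)}{n_2^{1/2}}+O(n^2\mc E(Y)).
\]
We divide by $n$, sum over $n\le Q$, and complete the sum in the main term:
\[
\sum_gw_g\sum_{n\le Q}\frac{\lambda_g(n^2)}n=2\,\frac{\zeta(2)}{\zeta(4)}L(3/2,f)+O\big(Q^{-1/4}+Q^2\mc E(Y)\big).
\]
The proposition now follows from \eqref{Nw}.
\end{proof}

\section{Moments of \texorpdfstring{$L$}{L}-values and the mass under GRH}\label{moments}

\subsection{Values at \texorpdfstring{$1$}{1}}
The following lemma is unconditional.

\begin{lem}\label{RQ}
For a fixed integer $m\ge1$ and $1\le Q\le\log k$, we have $\sum_{g\in B_k}R_Q(g)^{2m}\ll_m kQ^{-m/2}$.
\end{lem}

\begin{proof}
By the density theorem of Lau and Wu \cite[Theorem~1]{LW}, there is an absolute $\eta>0$ such that, for all but $O(k^{1/2})$ forms $g\in B_k$, the function $L(s,\sym g)$ has no zeros with $\operatorname{Re}s\ge1-\eta$, $|\operatorname{Im}s|\le k^\eta$. For these $g$, the Borel--Carath\'eodory and three circles theorems give $L(s,\sym g)\ll k^\epsilon$ for $\operatorname{Re}s\ge1-\eta/2$, $|\operatorname{Im}s|\le k^\eta/2$. Put $X=k^{1/(4m)}$. Perron's formula then gives $R_X(g)\ll k^{-\eta'}$ with $\eta'=\eta'(m)>0$. For the other $g$ we have $R_X(g)\ll(\log k)^3$. So $\sum_g\omega_gR_X(g)^{2m}$ is at most a negative power of $k$.

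Next we expand the $2m$-th power of $\sum_{Q<n\le X}\lambda_g(n^2)/n$, and apply the Hecke relations and \eqref{pet}. The coefficient of $\lambda_g(1)$ in $\prod_i\lambda_g(n_i^2)$ is at most $\prod_id(n_i^2)$. It is zero if some prime divides $N=\prod_in_i$ exactly once. Hence
\[
\sum_g\omega_g\big(R_Q(g)-R_X(g)\big)^{2m}\ll_m\sum_{\substack{N>Q^{2m}\\ N\text{ square-full}}}N^{-1+\epsilon}+e^{-k/2}\ll Q^{-m/2}.
\]
Thus $\sum_g\omega_gR_Q(g)^{2m}\ll_m Q^{-m/2}$ for every $m$. The case $Q=m=1$ gives $\sum_g\omega_gL(1,\sym g)^2\ll1$. Since $\omega_gL(1,\sym g)\asymp1/k$, the lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Central values}
Put $\mc L=\log\log k$. Let $L(s,\pi)$ be $L(s,f\otimes\chi_{-D})$ with $D\le k^3$, or $L(s,\sym g\times f)$. Let $\Lambda_\pi(p^r)$ be the sum of the $r$-th powers of its Satake parameters at $p$. On GRH, Chandee's inequality \cite[Theorem~2.1]{Ch} and Deligne's bound give, for $2\le x\le k$,
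\begin{equation}\label{chandee}
\log L(1/2,\pi)\le\sum_{p\le x}\frac{\Lambda_\pi(p)\rho_x(p)}{\sqrt p}+\frac12\sum_{p\le k}\frac{\Lambda_\pi(p^2)}p+O\Big(\frac{\log k}{\log x}\Big),
\end{equation}
where $\rho_x(p)=p^{-1/\log x}\log(x/p)/\log x\in[0,1]$. We shall use Soundararajan's method \cite{So} three times, so we state it in a general form.

\begin{lem}\label{sound}
Fix $C\ge1$ and $s>0$. Let $Z$, with values in $[-\infty,\infty)$, and $X_p$ $(p\le k)$, with values in $\mathbb R$, be random variables on a finite probability space. Write $\mf E$ for expectation. Suppose that for all $2\le x\le k$,
\[
Z\le\sum_{p\le x}\frac{X_p\,\rho_x(p)}{\sqrt p}+C\frac{\log k}{\log x}+C\log\mc L .
\]
Suppose also that there are independent random variables $X_p^*\in[-C,C]$ of mean zero, with $\sum_{p\le k}\mf E(X_p^{*2})/p\le s\mc L+C\log\mc L$, such that
\[
\big|\mf E(X_{p_1}\cdots X_{p_r})-\mf E(X^*_{p_1}\cdots X^*_{p_r})\big|\le k^{-1/C}
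\]
for all primes $p_i$, not necessarily distinct, with $p_1\cdots p_r\le k^{1/C}$. Then $\mf E(e^Z)\ll(\log k)^{s/2+\epsilon}$.
\end{lem}

\begin{proof}
Let $\epsilon$ be small and $k$ large. Taking $x=2$ shows that $Z\le2C\log k$. For $\epsilon\mc L\le V\le2C\log k$, put $x=k^{C/(\epsilon V)}\in[2,k]$. Split the sum over $p\le x$ as $P_1+P_2$, where $P_1$ contains the primes $p\le x^{1/\mc L}$. If $Z\ge V$, then $P_1\ge(1-3\epsilon)V$ or $P_2\ge\epsilon V$. Let $P_i^*$ be the corresponding sums of the $X_p^*$. For a sum over primes $p\le y$ with $y^{2m}\le k^{1/C}$, the $2m$-th moments of the starred and unstarred versions differ by at most $1$.

For $P_2$ take $m=\lfloor\epsilon V/(2C^2)\rfloor$. The sum of $1/p$ over its primes is $O(\log\mc L)$, so Hoeffding's inequality gives $\mf E(P_2^{*2m})\le(O(m\log\mc L))^m$. Hence $P_2\ge\epsilon V$ has probability at most $(O(\log\mc L/V))^m\ll e^{-2V}$.

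For $P_1$ take $m=\lfloor(1+\epsilon)V/2\rfloor$ and $\kappa=(1+\epsilon)/(1-3\epsilon)$. By independence,
\[
\mf E(P_1^{*2m})\le(2m)!\,\kappa^{-2m}\,\mf E(\cosh\kappa P_1^*)\ll(2m)!\,\kappa^{-2m}(\log k)^{\kappa^2s/2+\epsilon}.
\]
By Stirling's formula, $P_1\ge(1-3\epsilon)V$ has probability $\ll Ve^{-(1+\epsilon)V}(\log k)^{\kappa^2s/2+\epsilon}$.

Finally, $\mf E(e^Z)\le(\log k)^\epsilon+\int_{\epsilon\mc L}^\infty e^V\,\mathrm{Prob}(Z\ge V)\,dV$, and the lemma follows.
\end{proof}

Part (b) of the next proposition is a form of the estimate of Lester and Radziwi\l\l\ \cite{LR}. We include a proof because we need uniformity in $\ell$.

\begin{prop}\label{GRH}
Assume GRH. Let $k^{1/2}\le X\le k^2$ and $1\le\ell\le\log k$. Then, for an absolute constant $A'$,
\begin{enumerate}
\item[(a)] $\sum_{D\le X}|b(D)|^2\ll X(\log k)^\epsilon$;
\item[(b)] $\sum_{D\le X}|b(D)b(D+\ell)|\ll X(\log k)^{-1/4+\epsilon}$;
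\item[(c)] $\sum_{g\in B_k}w_g^2\ll k^{-1}(\log k)^{A'}$.
\end{enumerate}
\end{prop}

\begin{proof}
On GRH, the primes $p>(\log k)^3$ contribute $O(1)$ to $\log L(1,\sym f)$ and to $\sum_{p\le k}\lambda_f(p^2)/p$. So both quantities are $O(\log\mc L)$, and $\sum_{p\le k}\lambda_f(p)^2/p=\mc L+O(\log\mc L)$.

For $D\le k^3$ with $D\equiv0,3\bmod4$, write $D=D_0m_D^2$ with $-D_0$ fundamental. For other $D$ put $m_D=1$. For $\pi=f\otimes\chi_{-D_0}$ we have $\Lambda_\pi(p^2)=(\lambda_f(p^2)-1)\chi_{-D_0}(p)^2$. Since $\sum_{p|D}1/p\ll\log\mc L$, the second term in \eqref{chandee} is $-\mc L/2+O(\log\mc L)$. Replacing $\chi_{-D_0}(p)$ by $\leg{-D}{p}$ in the first term changes it by $O(\log d(m_D))$. So by \eqref{KZ}, for a suitable constant $C_1$,
\[
Z(D):=\log\big(|b(D)|^2(\log k)^{1/2}d(m_D)^{-C_1}\big)
\]
satisfies the first hypothesis of Lemma~\ref{sound}, with $X_2=0$ and $X_p(D)=\lambda_f(p)\leg{-D}{p}$ for odd $p$.

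Choose $D\le X$ uniformly at random. Define $X_p^*$ by the same formula as $X_p$, with $D$ uniform modulo $p$. The last hypothesis of the lemma holds by periodicity and the Chinese remainder theorem, and we may take $s=1$. Thus $\mf E(e^Z)\ll(\log k)^{1/2+\epsilon}$. The lemma applies equally to $(1+\epsilon)Z$, with $s=(1+\epsilon)^2$. As all moments of $d(m_D)$ are bounded, H\"older's inequality gives (a).

For (b) we argue in the same way with $\frac12(Z(D)+Z(D+\ell))$ and $\frac12(X_p(D)+X_p(D+\ell))$. For $p\nmid2\ell$, the mean of $\leg{-D}{p}\leg{-D-\ell}{p}$ modulo $p$ is $-1/p$. So the variance at $p$ is at most $\lambda_f(p)^2/2$, and we may take $s=1/2$. The resulting exponent of $\log k$ is $-1/2+1/4+\epsilon$.

For (c), choose $g\in B_k$ with probability proportional to $\omega_g$. Take $X_p=2\lambda_f(p)\lambda_g(p^2)$ and $Z=2\log L(1/2,\sym g\times f)-6\mc L$. Define $X_p^*$ by replacing the $\lambda_g(p)$ by independent Sato--Tate variables. The hypotheses hold with an absolute $s$, by \eqref{chandee} and \eqref{pet}. Hence $\sum_g\omega_gL(1/2,\sym g\times f)^2\ll(\log k)^{O(1)}$, and (c) follows from \eqref{ichino} and \eqref{L1}.
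\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
GRH implies the Lindel\"of hypothesis, so $b(D)\ll k^\epsilon$ for $D\le k^{1/2}$. With Proposition~\ref{GRH}(a) and Lemma~\ref{tail}, this gives
\[
\mc T(Y)\ll Y^{-1/2}(\log k)^\epsilon\quad(1\le Y\le\log k),\qquad\sum_gw_g\ll\mc T\ll(\log k)^\epsilon .
\]
Choose $Y=(\log k)^{1/(20A)}$ and $Q=Y^{1/10}$. By Proposition~\ref{GRH}(b), $Y^A\mc C(Y^A)\ll Y^{3A}(\log k)^{-1/5}=Y^{-A}$. Hence $Q^2\mc E(Y)\ll Q^{-1/2}(\log k)^\epsilon$. By H\"older's inequality, Proposition~\ref{GRH}(c) and Lemma~\ref{RQ},
\[
\sum_gw_g|R_Q(g)|\le\Big(\sum_gw_g\Big)^{1-\frac1m}\Big(\sum_gw_g^2\Big)^{\frac1{2m}}\Big(\sum_gR_Q(g)^{2m}\Big)^{\frac1{2m}}\ll Q^{-1/4}(\log k)^{\epsilon+\frac{A'}{2m}} .
\]
Fix $m$ large and $\epsilon$ small. Proposition~\ref{formula} then gives $N(F_f)=2+O(Q^{-1/5})$. \qed

\section{The mass of almost all lifts}\label{average}
In this section we prove Theorem~\ref{thm3}(ii), by averaging the error terms of Proposition~\ref{formula} over $f\in B_{2k-2}$. A subscript $f$ indicates the dependence on $f$.

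The $\phi_f$ form an orthonormal basis of $J_{k,1}^{cusp}$. We use the formula for the Fourier coefficients of Jacobi Poincar\'e series \cite[\S II.2]{GKZ}, with the trivial bound for the Kloosterman sums. For positive $D,D'\equiv0,3\bmod4$ it gives
\[
\frac1k\Big|\sum_fb_f(D)\overline{b_f(D')}\Big|\ll\delta_{D,D'}+\sum_{c\ge1}c^{1/2}\big|J_{k-3/2}\big(\pi\sqrt{DD'}/c\big)\big| .
\]
Since $J_a(t)\ll\min(a^{-1/3},(et/2a)^a)$, it follows that for $D,D'\le Ck$,
\begin{equation}\label{orth}
\frac1k\Big|\sum_fb_f(D)\overline{b_f(D')}\Big|\ll\delta_{D,D'}+O_C(k^{-1/3}).
\end{equation}
With Lemma~\ref{tail} we obtain, for $1\le Y\le\log k$,
\begin{equation}\label{avT}
\sum_f\mc T_f(Y)\ll kY^{-1/2},\qquad\sum_f\mc T_f\ll k .
\end{equation}

\subsection{Shifted convolution sums}
The idea of the next lemma, familiar from the study of small moments of central values (cf.\ \cite{RS}), is that $|b_f(D)|^2$ is concentrated where $\lambda_f(p)$ correlates with $\leg{-D}{p}$. This seldom happens for $D$ and $D+\ell$ at once.

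\begin{lem}\label{avC}
For fixed $X\ge1$, we have $\sum_f\mc C_f(X)=o(k)$ as $k\to\infty$.
\end{lem}

\begin{proof}
Fix a large $P$. All sums over $p$ below run over the odd primes $p\le P$. Put $s=\sum_p1/p$ and
\[
U_f(D)=\sum_p\frac{\lambda_f(p)}{\sqrt p}\leg{-D}{p},\qquad s(D,D')=\sum_p\frac1p\leg{-D}{p}\leg{-D'}{p}.
\]
By \eqref{heckeb},
\[
\big(U_f(D)-s(D,D')\big)b_f(D')=\sum_p\frac1{\sqrt p}\leg{-D}{p}\big(b_f(D'p^2)+b_f(D'/p^2)\big).
\]
The indices on the right are distinct. Let $D'\le2kX$, with $k$ large in terms of $P$ and $X$. By \eqref{orth}, the sum over $f$ of the squared modulus of this expression is $O(ks)$, with an absolute constant.

We apply this with $D'=D$ and with $D'=D+\ell$. Multiplying the two expressions by $b_f(D+\ell)$ and $b_f(D)$ respectively and subtracting eliminates $U_f(D)$. So by the Cauchy--Schwarz inequality and \eqref{orth},
\[
\sum_f|b_f(D)b_f(D+\ell)|\ll k\min\Big(1,\frac{s^{1/2}}{|s(D,D)-s(D,D+\ell)|}\Big).
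\]
For $1\le\ell\le X$, the function $s(D,D)-s(D,D+\ell)$ is periodic in $D$. By the Chinese remainder theorem it has mean $s+O_X(1)$ and variance $O(1)$. It is therefore at least $s/2$, except for a proportion $O_X(s^{-2})$ of the $D$. Hence $\limsup_{k\to\infty}k^{-1}\sum_f\mc C_f(X)\ll_Xs^{-1/2}$. Now let $P\to\infty$.
\end{proof}

\subsection{The weights}
\begin{lem}\label{avR}
For $1\le Q\le\log k$, we have $\sum_f\sum_gw_{g,f}|R_Q(g)|\ll kQ^{-1/4}$.
\end{lem}

\begin{proof}
Give pairs of functions the inner product $\E(v^{k-1/2}\sum_\nu h_\nu\overline{h'_\nu})$. The pairs $(h_0,h_1)$ attached to the various $f$ are orthogonal, of squared norm $2$. The inner product of such a pair with $(v^{1/2}g\overline{\vartheta_\nu})_\nu$ is $\lan\phi_f^\circ,g\ran$. So Bessel's inequality gives
\[
w^*_g:=\sum_fw_{g,f}\le2\,\E(v^k|g|^2\Theta)/\lan g,g\ran .
\]
By Jensen's inequality, $(w_g^*)^{4/3}\ll\E(v^k|g|^2\hgt^{2/3})/\lan g,g\ran$. We insert the Fourier expansion of $g$ in the region $v>1$, and use \eqref{pet} for $n\le k$ and \eqref{gam} for $n>k$. This gives
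\[
\sum_g(w_g^*)^{4/3}\ll k+\sum_{n\ge1}\frac{\Gamma(k-1/3,4\pi n)}{n^{2/3}\,\Gamma(k-1)}\sum_g\omega_g\lambda_g(n)^2\ll k+\sum_{n\le k}\Big(\frac kn\Big)^{2/3}\ll k .
\]
The lemma follows from H\"older's inequality and Lemma~\ref{RQ} with $m=2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}(ii)}
Fix $Q\ge2$ and put $Y=Q^{10}$. By \eqref{avT}, the Cauchy--Schwarz inequality and Lemma~\ref{avC}, we have $\sum_f\mc E_f(Y)\ll kY^{-1/4}+o(k)$. Proposition~\ref{formula} and Lemma~\ref{avR} now give
\[
\limsup_{k\to\infty}\frac1k\sum_{f\in B_{2k-2}}|N(F_f)-2|\ll Q^{-1/4},
\]
with an absolute implied constant. Since $Q$ is arbitrary and $|B_{2k-2}|\sim k/6$, the theorem follows. \qed

\end{document}
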